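\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\renewcommand{\theconjecture}{\Alph{conjecture}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Nm}{\mathcal{N}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
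\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[$\ell$-torsion bounds and solvable extensions]{$\ell$-torsion bounds for characters and the number of totally real solvable extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every solvable group $G$ we prove Malle's upper bound for totally real $G$-extensions, up to a factor $O((\log|G|)^8)$ in the exponent. Over $\Q$, for groups with nilpotent commutator subgroup, the factor is $O(\log|G|)$ and all signatures are allowed. The main step is a logarithmic bound for the $\ell$-rank of eigenspaces of class groups. It does not depend on the order of the character and holds for every prime $\ell$, including $\ell=2$.
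\end{abstract}

\maketitle

\section{Introduction}

Let $E/F$ be an extension of number fields of degree $n$. We write $\Disc(E/F)$ for the norm of its discriminant, and $\Gal(E/F)\le S_n$ for the Galois group of its Galois closure $\hat E/F$. This paper concerns the following two conjectures.

\begin{conjecture}[$\ell$-torsion conjecture, \cite{BS,Duk}]\label{conj:A}
For every prime $\ell$ and every $\epsilon>0$ we have $|\Cl_E[\ell]|=O_{\epsilon,n,\ell,F}(\Disc(E/F)^\epsilon)$.
\end{conjecture}

For a transitive group $1\ne G\le S_n$ let $N(F,G;X)$ be the number of $E/F$ with $\Gal(E/F)=G$ and $\Disc(E/F)\le X$. Let $\ind(g)$ be $n$ minus the number of cycles of $g$, and put $a(G)=\min_{g\neq1}\ind(g)$.

\begin{conjecture}[Malle's upper bound, \cite{Mal}]\label{conj:B}
For every $\epsilon>0$ we have $N(F,G;X)=O_{\epsilon,F,G}(X^{1/a(G)+\epsilon})$.
\end{conjecture}

Kl\"uners and Wang \cite{KW}, building on Alberts \cite{Alb}, show that for solvable extensions these conjectures are equivalent to each other and to the discriminant multiplicity conjecture. They prove Conjecture \ref{conj:A} for $\ell$-extensions and recover Conjecture \ref{conj:B} for nilpotent groups.

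For other solvable groups even the order of magnitude of the exponent is a problem. For Galois extensions of degree $n$ the predicted exponent lies between $1/n$ and $2/n$. Ellenberg and Venkatesh \cite{EV} obtained $3/8+\epsilon$ for $n\ge5$, and Lemke Oliver \cite{LO} obtained $4/\sqrt n$. He points out that a better power of $n$ requires new information on class groups, already for the groups $\F_p\rtimes\F_p^\times$. Our goal is to reach the predicted exponent, up to a power of $\log|G|$, for all solvable groups. We need a condition at the infinite places.

\begin{definition}
Let $F$ be totally real. We write $N^*(F,G;X)$ for the number of extensions counted by $N(F,G;X)$ such that the subfield of $\hat E$ fixed by the Fitting subgroup $\Fit(G)$ is totally real or CM.
\end{definition}

The condition holds if $E$ is totally real or CM. It is vacuous if $F=\Q$ and the commutator subgroup $G'$ is nilpotent. Throughout, $C$ denotes an absolute constant, not always the same one.

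\begin{theorem}\label{thm:count}
Let $F$ be totally real and let $1\neq G\le S_n$ be transitive and solvable. Then
\[N^*(F,G;X)=O_{F,G}\bigl(X^{C(\log|G|)^8/a(G)}\bigr).\]
If $G'$ is nilpotent, then $(\log|G|)^8$ can be replaced by $\log|G|$.
\end{theorem}

\begin{corollary}\label{cor:count}
Consider number fields of degree $n>1$ and absolute discriminant at most $X$.
\begin{enumerate}
\item There are $O_n(X^{C(\log n)^8/n})$ totally real solvable ones which are Galois or primitive.
\item There are $O_n(X^{C\log n/n})$ Galois ones whose group has nilpotent commutator subgroup.
\item If $n$ is prime, there are $O_n(X^{C\log n/n})$ solvable ones.
\end{enumerate}
\end{corollary}

Cyclic fields give $\gg_n X^{1/n}$ fields in each case, so these exponents are sharp up to the logarithmic factors. Part (ii) covers all metabelian groups, in particular $\F_q\rtimes\F_q^\times$ for every prime power $q$.

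Theorem \ref{thm:count} rests on the following bound. Let $D_F$ be the absolute discriminant of $F$, let $\Nm$ be the absolute norm, and let $\omega$ be the mod $\ell$ cyclotomic character. For a finite set $S$ of primes, $G_S$ is the Galois group of the maximal extension of $F$ unramified outside $S$ and infinity.

\begin{theorem}\label{thm:selmer}
Let $F$ be totally real of degree $d$, let $\ell$ be any prime, and let $k$ be a finite field of characteristic $\ell$. Let $\chi:G_F\to k^\times$ be a character which takes the same value on all complex conjugations and is not a power of $\omega$. Let $\fn$ be an ideal divisible by $\ell$ and by the conductor of $\chi$, and let $S$ be the set of its prime divisors. Then
\[\dim_k H^1(G_S,\chi)\le C\log(d^dD_F\Nm\fn).\]
\end{theorem}

\begin{corollary}\label{cor:class}
Let $K/\Q$ be abelian of conductor $f$, and let $\chi:\Gal(K/\Q)\to k^\times$ be a character which is not a power of $\omega$. Then
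\[\dim_k\Hom_{\Gal(K/\Q)}(\Cl_K,\chi)\le C\log(\ell f).\]
\end{corollary}

For $\chi$ of order $n$, the class number of the field cut out by $\chi$ gives only $O(n\log f)$, and a power saving for $\ell$-torsion changes only the constant. The point is that $n$ has disappeared. We do not prove Conjecture \ref{conj:A} or \ref{conj:B}. The former would need $o(\log f)$ for fixed $\ell$ and $n$.

The reason behind Theorem \ref{thm:selmer} is that $r$ independent cohomology classes force exponentially many (in $r$) Hilbert cusp forms to be congruent to one Eisenstein series, while the number of forms is polynomial in the level. We prove this by Taylor--Wiles patching \cite{TW}, with auxiliary primes chosen so that a matrix of cup products becomes generic. We never determine the patched ring. We only bound the degree of a weighted tangent cone, and this is what allows $\ell=2$, as general solvable groups require.

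Several ideas come from earlier work. The link between Eisenstein congruences and class groups is due to Ribet \cite{Rib}. Ranks of Eisenstein Hecke algebras were related to class groups and cup products in \cite{CE,WWE}. Dummigan \cite{Dum} proposed using deformation rings to turn a Selmer rank $r$ into a factor $2^r$ of a modular degree. Residually reducible patching goes back to Skinner and Wiles \cite{SW}, and Dotto and Thorne \cite{DT} recently developed a tame analogue of it over totally real fields. We use no modularity theorem, and we claim no priority for patching in this setting. Alberts \cite{Alb2} counts $\mathrm{PGL}_2(\F_q)$-fields by dimensions of spaces of modular forms, using Serre's conjecture.

Sections \ref{sec:forms}--\ref{sec:algebra} are preparatory. Theorem \ref{thm:selmer} is proved in Section \ref{sec:torsion} and Theorem \ref{thm:count} in Section \ref{sec:malle}.

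\section{Eisenstein Congruences}\label{sec:forms}

In this section we construct the modules to be patched. We keep the notation of Theorem \ref{thm:selmer} and write $h^i=\dim_kH^i$ and $\chi(v)=\chi(\Frob_v)$. Here and in Section \ref{sec:primes} we assume:
\begin{equation}\label{eq:H}
d\ge4\text{ is even, and }\chi(c)=-1\text{ for all complex conjugations }c.
\end{equation}
The second condition is automatic for $\ell=2$. Let $\OO$ be the ring of integers of a finite extension of $\Q_\ell$, with uniformizer $\varpi$ and residue field $k$. We enlarge it when necessary.

\begin{lemma}\label{lem:cusp}
There is a multiple $\fn'$ of $(1+\ell^2)\fn$ with $\Nm\fn'\le(d^dD_F\Nm\fn)^C$, and a cuspidal Hilbert eigenform of level $\fn'$ and parallel weight at least $2$, which is ordinary at all $v\mid\ell$ and has $T_v$-eigenvalue congruent to $1+\chi(v)$ for all $v\nmid\fn'$.
\end{lemma}

\begin{proof}
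Put $\fn_1=(1+\ell^2)\fn$. By Weiss \cite{Wei}, every narrow ray class modulo $\fn_1$ contains a prime of norm at most $(d^dD_F\Nm\fn_1)^C$. Take such a prime $\fq=(\pi)$ with $\pi$ totally positive and $\pi\equiv1\bmod\fn_1$, and put $\fn'=\fn_1\fq$. We use three facts on Hilbert modular forms of parallel weight $\kappa$.
\begin{enumerate}
\item[(a)] A form with integral expansions at the cusps $\infty$ of all components has integral constant terms at all $\ell$-unramified cusps (the $q$-expansion principle, see \cite{Sil}).
\item[(b)] For given level and nebentypus and large $\kappa$, the map sending an integral form to its constant terms at the $\ell$-unramified cusps surjects onto the integral systems of constant terms with that nebentypus \cite[Theorem 1]{Sil}.
\item[(c)] If these constant terms vanish, then the ordinary projection of the form is cuspidal \cite[Theorem 5.1]{DK}.
\end{enumerate}
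Choose a large even $\kappa\equiv2\bmod(\ell-1)$. The Teichm\"uller lift $\varphi$ of $\chi\omega^{-1}$ is totally even. Let $\mathcal E$ be the Eisenstein series of weight $\kappa$, level $\fn$ and nebentypus $\varphi$ whose normalized coefficient at $\mathfrak a$ is $\sum_{\mathfrak r\mid\mathfrak a,\,(\mathfrak r,\fn)=1}\varphi(\mathfrak r)\Nm\mathfrak r^{\kappa-1}$. On each component put
\[f(z)=\mathcal E(z)-\mathcal E((1+\ell^2)z),\qquad g(z)=f(z)-f(\pi z).\]
Then $g$ has level $\fn'$ and first coefficient $1$. It satisfies $U_vg=g$ for $v\mid\ell$ and $T_vg\equiv(1+\chi(v))g$ for $v\nmid\fn'$.

The constant terms of $f$ at the cusps $\infty$ vanish, so (a) applies to $f$. By the choice of $\pi$, the map $z\mapsto\pi z$ preserves each cusp of level $\fn_1$, and the constant term of $f(\pi z)$ at a cusp is that of $f$ multiplied by $1$ or $\Nm\fq^{-\kappa}$. As $\Nm\fq\equiv1\bmod\ell$, the constant terms of $g$ at the $\ell$-unramified cusps are divisible by $\ell$. By (b) they are those of $\ell g'$ for an integral form $g'$ of nebentypus $\varphi$. By (c) the ordinary projection of $g-\ell g'$ is a cusp form, and it is congruent to $g$. The Deligne--Serre lifting lemma now gives the eigenform.
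\end{proof}

Enlarging $S$ can only enlarge $H^1(G_S,\chi)$, so from now on we replace $\fn$ by $\fn'$.

\begin{definition}
An \emph{auxiliary set of level $N\ge1$} is a finite set $Q$ of primes $v\notin S$ with $\Nm v\equiv1\bmod\ell^N$ and $\chi(v)\ne1$. We write $\Delta_v$ for the maximal $\ell$-quotient of $(\OO_F/v)^\times$, and $\Delta_Q=\prod_{v\in Q}\Delta_v$.
\end{definition}

\begin{proposition}\label{prop:forms}
For each auxiliary set $Q$ there are a finite flat local $\OO$-algebra $T$ with residue field $k$, a $T$-module $M$, and a continuous representation $\rho:G_{S\cup Q}\to\GL_2(T\otimes_\OO\overline\Q_\ell)$ with the following properties.
\begin{enumerate}
\item The determinant of $\rho$ has values in $\OO^\times$ and lifts $\chi$. The traces of $\rho$ lie in $T$, generate it, and reduce to $\chi+1$.
\item There is a homomorphism $\OO[\Delta_Q]\to T$ which makes $M$ a free $\OO[\Delta_Q]$-module of rank between $1$ and $D_F^{5/2}\Nm\fn^4$.
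\item If $\tau\in G_F$ is a complex conjugation or lies in an inertia group at a prime of $S$, then $\tr\rho(\tau)$ is a root of a monic polynomial over $\OO$ which does not depend on $Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
This is the usual construction, see \cite[\S2]{Tay2}. We check that it applies here. Let $B/F$ be the quaternion algebra ramified exactly at the infinite places, and let $\mathbb A$ be the finite adeles of $F$. Let $U\le\GL_2(\hat\OO_F)$ consist of the matrices congruent to $\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)$ modulo $\fn$ and to $1$ modulo $1+\ell^2$.

Suppose that $\gamma\in B^\times$ lies in a conjugate of $U\mathbb A^\times$. Then the trace of $\gamma/\bar\gamma$ is an integer of $F$, congruent to $2$ modulo $1+\ell^2\ge5$, with all conjugates in $[-2,2]$. So it equals $2$, and $\gamma\in F^\times$. Thus all isotropy groups are trivial, and Eichler's mass formula gives
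\[\#\bigl(B^\times\backslash\GL_2(\mathbb A)/U\mathbb A^\times\bigr)\le2^{1-d}|\Cl_F|\,|\zeta_F(-1)|\,\Nm\fn^4\le D_F^{5/2}\Nm\fn^4.\]
Here we used $|\Cl_F|\le D_F\zeta_F(2)$ and $|\zeta_F(-1)|=(2\pi^2)^{-d}D_F^{3/2}\zeta_F(2)$.

Transfer the form of Lemma \ref{lem:cusp} to $B$ by Jacquet--Langlands. Its coefficient module $\bigotimes\mathrm{Sym}^{\kappa-2}\OO^2$ has the trivial quotient $k$, and the matrices defining $\prod_{v\mid\ell}U_v$ kill the kernel modulo $\varpi$. Since the form is ordinary, its image under this quotient map is nonzero. Lifting again, we get an ordinary eigenform of weight $2$ and level $U$ with the same residual eigenvalues. Let $\theta$ be its central character.

Let $U_0(Q)\le U$ be the subgroup which is upper triangular modulo the primes of $Q$. Let $U_Q$ be the kernel of the map $U_0(Q)\to\Delta_Q$ given by the ratio of the diagonal entries. The $\OO$-valued functions on $B^\times\backslash\GL_2(\mathbb A)/U_Q$ with central character $\theta$ form a free $\OO[\Delta_Q]$-module, because the isotropy groups are trivial. Let $M$ be the direct summand on which the $U_v$ with $v\mid\ell$ are invertible, and on which $T_v-1-\chi(v)$ for $v\notin S\cup Q$ and $U_v-1$ for $v\in Q$ are nilpotent modulo $\varpi$. Let $T$ be the algebra generated on $M$ by these $T_v$. It is reduced.

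The representations attached to the eigenforms in $M$ \cite{Car,Wil,Tay} give $\rho$, and (i) follows from Chebotarev's theorem. For $v\in Q$ we have $\chi(v)\not\equiv\Nm v^{\pm1}$, so no form in $M$ is a twist of Steinberg at $v$. Hence the forms in $M^{\Delta_Q}$ are old at $Q$. Each ordinary eigenform of level $U$ with central character $\theta$ and the given residual eigenvalues has exactly one stabilization in $M$. This gives the bounds for the rank. By local-global compatibility, $\rho$ restricted to a decomposition group at $v\in Q$ is a sum $\xi\oplus\xi'$ with $\xi$ residually trivial, and $\Delta_v$ acts through $\xi^{\pm1}$ on inertia. For a Frobenius element $\phi$, the values $\xi(\phi)$ and $\xi'(\phi)$ lie in $T$ by Hensel's lemma. So does
\[\xi(\tau)=\frac{\tr\rho(\phi\tau)-\xi'(\phi)\tr\rho(\tau)}{\xi(\phi)-\xi'(\phi)}.\]
This proves (ii).

For (iii), complex conjugations have trace $0$. At $v\mid\ell$ each representation has an unramified quotient \cite{Wil}, so the trace on inertia is determined by $\theta$. At the other $v\in S$ only finitely many inertial types have a vector fixed by $U$.
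\end{proof}

\section{Auxiliary Primes and Cup Products}\label{sec:primes}

We now choose the sets $Q$. Put $m=2d+|S|$. For an auxiliary set $Q$ let $\cA\subset H^1(G_{S\cup Q},k)$ be the space of homomorphisms which are unramified at $S$ and at infinity.

If $\eta$ is one of $\chi^{\pm1}$, $\omega\chi^{\pm1}$ and $v\in Q$, then all local cohomology groups $H^i(G_v,\eta)$ vanish. In particular $H^1(G_{S\cup Q},\eta)=H^1(G_S,\eta)$, and we denote this group by $H^1(\eta)$.

\begin{proposition}\label{prop:primes}
There is $q_0$ such that for all $q\ge q_0$ and $N\ge1$ there is an auxiliary set $Q$ of level $N$ and size $q$ with the following properties.
\begin{enumerate}
\item $\dim\cA<q$.
\item For each $\eta\in\{\chi,\chi^{-1}\}$ there is a quotient $H_\eta$ of $H^2(G_{S\cup Q},\eta)$ of dimension $\max(h^1(\eta)-m,0)$ such that the cup product $\cA\to\Hom(H^1(\eta),H_\eta)$ is surjective.
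\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\eta\in\{\chi,\chi^{-1}\}$ and put $\eta^*=\omega\eta^{-1}$. Both characters are nontrivial. They are distinct, by parity if $\ell$ is odd, and because $\chi$ has odd order if $\ell=2$. Fix spaces of cocycles on $G_S$ representing $H^1(\eta)$ and $H^1(\eta^*)$. For $t=\sum b_i\otimes b_i^*\in H^1(\eta)\otimes H^1(\eta^*)$ put $z_t=\sum b_i\cup b_i^*$. Let $W_\eta$ be the space of pairs $(t,\zeta)$, where $\zeta:G_S\to k(1)$ is a cochain with $d\zeta=z_t$. It has finite dimension. Put $q_0=\dim W_\chi+\dim W_{\chi^{-1}}$.

\emph{Choice of $Q$.} Let $\Sigma$ be the set of $\sigma\in G_S$ which fix $\mu_{\ell^N}$ and satisfy $\chi(\sigma)\neq1$. It is nonempty, since $\chi$ has order prime to $\ell$ and is not a power of $\omega$. Each $\sigma\in\Sigma$ defines a linear form on $W_\eta$:
\[\lambda_\sigma(t,\zeta)=\zeta(\sigma)+\frac{\eta^*(\sigma)}{\eta^*(\sigma)-1}\sum_ib_i(\sigma)b_i^*(\sigma).\]
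Let $\Gamma\le G_S$ be the subgroup which fixes $\mu_{\ell^N}$ and lies in $\ker\chi$. We claim:
\begin{equation}\label{eq:claim}
\lambda_\sigma(t,\zeta)=0\text{ for all }\sigma\in\Sigma\quad\Longrightarrow\quad t=0\text{ and }\zeta|_\Gamma=0.
\end{equation}
If $g\in\Gamma$ is killed by all $b_i$ and $b_i^*$, then $\lambda_{g\sigma}(t,\zeta)=\lambda_\sigma(t,\zeta)+\zeta(g)$. So the hypothesis gives $\zeta(g)=0$. For the commutator of $g,h\in\Gamma$ this says
\[\sum_i\bigl(b_i(g)b_i^*(h)-b_i(h)b_i^*(g)\bigr)=0.\]
As $G_S/\Gamma$ is abelian, $H^1(\eta)$ and $H^1(\eta^*)$ embed into distinct eigenspaces of $\Hom(\Gamma,k)$. Hence the last identity forces $t=0$. The same argument then applies to every $g\in\Gamma$, and \eqref{eq:claim} follows.

The forms $\lambda_\sigma$ depend only on the image of $\sigma$ in a finite quotient of $G_S$. By Chebotarev's theorem we can choose an auxiliary set $Q$ of level $N$ and size $q$, with decomposition groups $G_v$, such that \eqref{eq:claim} holds for both $\eta$ with $\Sigma$ replaced by $\{\Frob_v:v\in Q\}$.

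\emph{Proof of} (i). Let $V\subset F^\times/F^{\times\ell}$ consist of the classes which have valuation divisible by $\ell$ everywhere and are local $\ell$-th powers at $Q$. Class field theory gives
\[\dim\cA=q+\dim V-\dim\OO_F^\times/\OO_F^{\times\ell}.\]
By \eqref{eq:claim} with $t=0$, the group $V$ embeds into $H^1(G_S/\Gamma,\mu_\ell)$. This group is zero for odd $\ell$ and has dimension at most $2$ for $\ell=2$. In both cases $\dim\cA\le q-d+2<q$.

\emph{Proof of} (ii). For a set $R$ of places let $H^i_R$ be the cohomology of $G_{S\cup Q}$ with compact support at $R$. It is defined by the shifted cone of the restriction of cochains to the groups $G_v$, $v\in R$, with Tate cochains at real places. Let $S'$ be $S$ together with the real places. Poitou--Tate duality and local duality give perfect cup product pairings
\[H^i_{S'}(Y)\times H^{3-i}_Q(Y^\vee(1))\to k\]
for finite $k[G_{S\cup Q}]$-modules $Y$, see \cite[Chapters 5 and 6]{Nek}. We have $H^1_Q(\eta^*)=H^1(\eta^*)$. Hence the cup product maps
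\begin{equation}\label{eq:two}
H^1_{S'}(k)\to\Hom\bigl(H^1(\eta),H^2_{S'}(\eta)\bigr),\qquad H^1(\eta)\otimes H^1_Q(\eta^*)\to H^2_Q(k(1))
\end{equation}
are transposes of each other up to sign.

We show that the second map is injective. For $v\in Q$ write $b_i^*|_{G_v}=dn_{i,v}$ with $n_{i,v}\in k$. If $t$ is in the kernel, there is a cochain $\zeta$ on $G_{S\cup Q}$ with $d\zeta=z_t$ and $\zeta|_{G_v}=-\sum b_i\cup n_{i,v}$ for all $v\in Q$. On the kernel of $G_{S\cup Q}\to G_S$ this cochain is an equivariant homomorphism, and it kills the inertia groups at $Q$. So $\zeta$ factors through $G_S$. The local conditions say that $\lambda_{\Frob_v}(t,\zeta)=0$ for $v\in Q$, and therefore $t=0$.

So the first map in \eqref{eq:two} is surjective. Now forget the supports. The image of $H^1_{S'}(k)$ lies in $\cA$. The image of $H^2_{S'}(\eta)$ is the kernel of $H^2(G_{S\cup Q},\eta)\to\bigoplus_{v\in S'}H^2(G_v,\eta)$. By the Euler characteristic formula this kernel has dimension at least $h^1(\eta)-d-|S'|=h^1(\eta)-m$. We obtain $H_\eta$ by projecting $H^2(G_{S\cup Q},\eta)$ onto a subspace of this kernel of the required dimension.
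\end{proof}

\section{A Multiplicity Bound}\label{sec:algebra}

This section is commutative algebra, and it supplies the exponential growth. Put $e=2$ if $\ell=2$ and $e=1$ otherwise. For a matrix $A$ let $A^{(e)}$ be the matrix of $e$-th powers of its entries. It has the same rank as $A$.

Let $\cP=k[[a,x]]$, where $a=(a_1,\dots,a_w)$ and $x$ is an $r^+\times r^-$ matrix of variables. Give the $a_i$ degree $1$ and the $x_{ij}$ degree $3$. The \emph{initial form} of a power series is its part of lowest degree. Let $\cS=k[[y_1,\dots,y_q]]$ with $q\ge r^++r^-$.

\begin{proposition}\label{prop:mult}
Let $\mu,m\ge1$, and let $\cP\to\Mat_{\mu\times\mu}(\cS)$ be a continuous $k$-algebra homomorphism whose image contains the scalar matrices. Let $I$ be its kernel. Let $\cA\subset\bar k^w$ be a subspace with $\dim\cA<q$, and let $A^\pm:\cA\to\Mat_{s^\pm\times r^\pm}(\bar k)$ be surjective linear maps, where $s^\pm=\max(r^\pm-m,0)$. Suppose that every common zero $(a,x)$ over $\bar k$ of the initial forms of $I$ satisfies
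\begin{equation}\label{eq:cone}
a\in\cA,\qquad\rk x\le1,\qquad A^+(a)^{(e)}x=0,\qquad A^-(a)^{(e)}x^{\mathsf T}=0.
\end{equation}
Then $(4/3)^{r^\pm}\le3^{m+1}4^{4m}\mu$.
\end{proposition}

For a subvariety $Y$ of a product of two projective spaces with hyperplane classes $H$ and $\xi$, put
\[W(Y)=\sum_i3^{-i}\,(H^{\dim Y-i}\xi^i\cdot Y).\]
Let $R$ be the bigraded coordinate ring of $Y$. Summing its Hilbert polynomial gives
\begin{equation}\label{eq:hilb}
\sum_{i+3j<n}\dim R_{i,j}\sim\frac{W(Y)}3\cdot\frac{n^{\dim R}}{(\dim R)!}\qquad(n\to\infty).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:mult}]
By symmetry it suffices to treat $r=r^-$. We may assume $r>4m$.

\emph{Step 1: passing to a cone.} The ring $\cP/I$ is a finite torsion-free $\cS$-algebra. Its quotient $R$ by a minimal prime contains $\cS$ and has rank at most $\mu$ over $\cS$, because its fraction field is a residue field of a commutative algebra of $\mu\times\mu$ matrices. Let $\mathcal F^n\subset R$ be generated by the monomials of degree at least $n$. Then $(y)^nR\subset\mathcal F^n$ and $\mathcal F^{3n}\subset\fm_R^n$. So the associated graded ring has dimension $q$, and $\dim_kR/\mathcal F^n\le(\mu+o(1))n^q/q!$.

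Extend scalars to $\bar k$, and replace the ideal of this graded ring by its initial ideal with respect to the degree in $x$. This preserves the Hilbert function. It also preserves \eqref{eq:cone}, since these conditions are bihomogeneous. Dividing by a minimal prime of dimension $q$, we obtain an irreducible bihomogeneous variety $Z$ of dimension $q$ satisfying \eqref{eq:cone}, with
\begin{equation}\label{eq:upper}
\sum_{i+3j<n}\dim\bar k[Z]_{i,j}\le(\mu+o(1))\,n^q/q!.
\end{equation}

\emph{Step 2: the image of $Z$ in $\cA$ is large.} Let $c$ be its codimension, and let $j^\pm$ be the dimension of $\ker A^\pm(a)$ at its generic point. Since $\dim Z>\dim\cA$, we have $x\neq0$ generically. By \eqref{eq:cone} the generic fibre has dimension at most $j^++j^--1$. Hence $c\le j^++j^--2$. Put $j=\max(j^+,j^-)$. The codimension formula for determinantal varieties gives $c\ge j(j-m)$. So $j(j-m)\le2j-2$, and
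\[j\le m+1,\qquad c\le2m.\]
Also $a\ne0$ generically, since $q\ge r^++r^-$. Thus $Z$ defines a variety $Y$ in $\PP(\cA)\times(\PP^{r^+-1}\times\PP^{r-1})$, where the second factor carries the Segre embedding. By \eqref{eq:hilb} and \eqref{eq:upper} we have $W(Y)\le3\mu$.

Let $Y_0$ be the image of $Y$ in $\PP(\cA)\times\PP^{r-1}$. The generic fibre of $Y\to Y_0$ has dimension $f\le j^+-1\le m$. Write the Segre class as $\xi^++\xi^-$. Keeping only the term $(\xi^+)^f(\xi^-)^i$ of $(\xi^++\xi^-)^{f+i}$, the projection formula gives $W(Y)\ge3^{-f}W(Y_0)$. Hence
\begin{equation}\label{eq:Y0}
W(Y_0)\le3^{m+1}\mu.
\end{equation}

\emph{Step 3: a torus degeneration.} The variety $Y_0$ lies in
\[\mathcal I=\{(a,u)\in\PP(\cA)\times\PP^{r-1}:A^-(a)^{(e)}u=0\}.\]
The geometric fibres of $\mathcal I\to\PP^{r-1}$ are, as sets, linear spaces of codimension $r-m$. So $\dim\mathcal I=\dim\PP(\cA)+m-1$, and $Y_0$ has codimension less than $3m$ in $\mathcal I$.

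Choose coordinates on $\cA$ which include the entries of $A^-$. The torus $\mathbb G_m^r$ acts on $\mathcal I$: it multiplies the $j$-th column of $A^-$ by $\lambda_j$ and $u_j$ by $\lambda_j^{-e}$. By Borel's fixed point theorem on the Chow variety, $Y_0$ degenerates to an invariant effective cycle in $\mathcal I$. Let $Y_1$ be one of its components. It is invariant, it has the same dimension as $Y_0$, and $W(Y_1)\le W(Y_0)$. Its image in $\PP^{r-1}$ is a coordinate subspace $\PP^h$ with $h\ge r-3m$.

\emph{Step 4: comparison with a complete intersection.} Over a geometric generic point $u$ of $\PP^h$, the affine cone over the fibre of $\mathcal I$ is the product of $K^{r-m}$ and an affine space. Here $K$ is the hyperplane of rows $\alpha$ with $\alpha^{(e)}u=0$. A component of the cone over the fibre of $Y_1$ has codimension less than $3m$ in it. Choose coordinates on each factor, and among them a transcendence basis for this component. Fewer than $3m$ coordinates are omitted. So there are $t=r-4m$ rows for which the projection to $K^t$ is dominant.

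Keep these rows and the $h+1$ columns belonging to $\PP^h$. Then $Y_1$ projects dominantly to
\[Y_2=\{(A,u)\in\PP(\Mat_{t\times(h+1)})\times\PP^h:A^{(e)}u=0\}.\]
The coordinate ring of $Y_1$ therefore contains a polynomial ring over that of $Y_2$ in $\dim Y_1-\dim Y_2$ variables of bidegree $(1,0)$. By \eqref{eq:hilb} this gives $W(Y_2)\le W(Y_1)$.

The variety $Y_2$ is irreducible. As $t\le h$, it has points with $\rk A=t$, and there its $t$ equations have independent differentials with respect to $u$. So its class is $(eH+\xi)^t$, and
\[W(Y_2)=3^{-h}(3+e)^t\ge3^{-r}4^{r-4m}.\]
Together with \eqref{eq:Y0} this proves the proposition.
\end{proof}

\section{$\ell$-torsion Bounds for Characters}\label{sec:torsion}

We now prove Theorem \ref{thm:selmer}. The first task is to find the equations \eqref{eq:cone} in the Hecke algebra. Assume \eqref{eq:H}, put $r^\pm=h^1(\chi^{\pm1})$, and fix $q\ge\max(q_0,r^++r^-)$. Take $Q$ as in Proposition \ref{prop:primes} and $T,M,\rho$ as in Proposition \ref{prop:forms}.

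Let $\mathcal G$ be the maximal abelian pro-$\ell$ quotient of $G_{S\cup Q}$. Let $g_1,\dots,g_w\in\ker\chi$ map to a basis of $\mathcal G/\mathcal G^\ell$. We identify $H^1(G_{S\cup Q},k)$ with $k^w$ by $\psi\mapsto(\psi(g_i))_i$, and we use the same letter for $\cA$ and $\cA\otimes\bar k$.

\begin{lemma}\label{lem:rel}
There are a surjection $\cP\to T/\varpi$, surjective linear maps $A^\pm$ as in Proposition \ref{prop:mult}, and finitely many elements of the kernel of $\cP\to T/\varpi$, such that the common zeros of their initial forms satisfy \eqref{eq:cone}. The number of these elements, the degrees of their initial forms, and $w$ are bounded independently of $Q$ and $N$.
\end{lemma}

\begin{proof}
We have $w\le h^1(G_S,k)+q$. Choose $\sigma_0$ with $\chi(\sigma_0)\ne1$. By Hensel's lemma the eigenvalues of $\rho(\sigma_0)$ lie in $T$, and they differ by a unit. Write $\rho=\left(\begin{smallmatrix}\alpha&\beta\\\gamma&\delta\end{smallmatrix}\right)$ in an eigenbasis. Then $\alpha(g)$ and $\delta(g)$ are $T$-linear combinations of $\tr\rho(g)$ and $\tr\rho(\sigma_0g)$. They lie in $T$, and we order the basis so that they reduce to $\chi$ and $1$. The products $\beta(g)\gamma(h)=\alpha(gh)-\alpha(g)\alpha(h)$ lie in the maximal ideal of $T$.

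Let $\cB$ and $\cC$ be the finitely generated $T$-modules spanned by the values of $\beta$ and $\gamma$, and put $J=\cB\cC\subset T$. In $\bar T=T/(J,\varpi)$ we have $\alpha=\chi\Psi$ and $\delta=\Psi^{-1}$ for a character $\Psi$ of $\mathcal G$. Hence $\bar T$ is generated by the elements $\alpha(g_i)-1$. Moreover $\beta/\delta$ is a cocycle for the character $\chi\Psi^2$, with values in $\cB\otimes\bar T$, which vanishes at $\sigma_0$.

Let $\Lambda=k[[\mathcal G]]$, with maximal ideal $\fm$ and tautological character $\Psi_0$. It is a quotient of $k[[a]]$ by $1+a_i\mapsto g_i$. Let $\cB_0$ be the compact $\Lambda$-module carrying the universal cocycle for $\chi\Psi_0$ which vanishes at $\sigma_0$. The dual of $\cB_0/\fm\cB_0$ is $H^1(\chi)$. So a basis $(\beta_j)$ of $H^1(\chi)$ gives a minimal presentation $\cB_0=\Lambda^{r^+}/\mathcal K$. The cocycle $\beta/\delta$ gives a map $\cB_0\to\cB\otimes\bar T$, which is semilinear for the substitution $a_i\mapsto(1+a_i)^2-1$. Lift the images of the standard generators to $b_1,\dots,b_{r^+}\in\cB$. They generate $\cB$ by Nakayama's lemma. In the same way the cocycle $\gamma/\alpha$ for $\chi^{-1}\Psi^{-2}$ gives generators $c_1,\dots,c_{r^-}$ of $\cC$. The map
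\[\cP\to T/\varpi,\qquad a_i\mapsto\alpha(g_i)-1,\quad x_{ij}\mapsto b_ic_j\]
is then surjective. We exhibit three kinds of elements of its kernel.

\emph{Minors.} The $2\times2$ minors of $x$ lie in the kernel. They give $\rk x\le1$.

\emph{Inertia.} Let $\tau\in\ker\chi$ be as in Proposition \ref{prop:forms}(iii). In $T/\varpi$ we have
\[(\alpha(\tau)-1)^2+\beta(\tau)\gamma(\tau)=\alpha(\tau)(\tr\rho(\tau)-2).\]
The $\nu$-th power of the right side is zero, for some $\nu$ independent of $Q$. The element $\alpha(\tau)-1$ is the image of a power series whose part of degree $1$ is the linear form $\psi\mapsto\psi(\tau)$. The element $\beta(\tau)\gamma(\tau)$ is the image of a series in the ideal $(x)$. So, if this linear form is nonzero, its $2\nu$-th power is an initial form of the kernel. Finitely many $\tau$, chosen independently of $Q$, cut out $\cA$.

\emph{Cup products.} We claim that the image of $\mathcal K$ in
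\[(\fm/\fm^2)^{r^+}=\bigl(H^1(G_{S\cup Q},k)\otimes H^1(\chi)\bigr)^\vee\]
contains every functional which factors through the cup product. Indeed, a nonzero tensor $\sum\psi_j\otimes\beta_j$ defines a quotient $P$ of $(\Lambda/\fm^2)^{r^+}$ which is an extension of $k^{r^+}$ by $k$. If the tensor annihilates $\mathcal K$, then $P$ is a quotient of $\cB_0$, so the class $(\beta_j)_j$ lifts to $P$. The obstruction to this lifting is $\sum\psi_j\cup\beta_j$, which therefore vanishes. Taking annihilators proves the claim.

Let $L(\psi)$ be the $s^+\times r^+$ matrix of the map $H^1(\chi)\to H_\chi$ given by cup product with $\psi$. By the claim there are $s^+$ relations in $\cB_0$ whose matrix has linear part $L(a)$. Substitute $2a_i+a_i^2$ for $a_i$. This gives a matrix $\tilde L(a)$ of power series which begins in degree $e$, with $2L(a)$ if $\ell$ is odd and with $L(a_1^2,\dots,a_w^2)$ if $\ell=2$. In both cases this part is $A^+(a)^{(e)}$ for a linear map $A^+$. It is surjective on $\cA$, by Proposition \ref{prop:primes}(ii) and because $\cA$ is defined over $\F_\ell$.

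The entries of $\tilde L(a)(b_j)_j$ vanish in $\cB\otimes\bar T$. Multiplying by the $c_j$, we see that the entries of $\tilde L(a)x$ lie in the image of $J^2$ in $T/\varpi$. Series in $(x)^2$ begin in degree at least $6>3+e$. So the entries of $A^+(a)^{(e)}x$ are initial forms of the kernel. The same argument for $\cC$, with the substitution $(1+a_i)^{-2}-1$, gives the entries of $A^-(a)^{(e)}x^{\mathsf T}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:selmer}]
First assume \eqref{eq:H}, and apply Lemma \ref{lem:rel} for every level $N$. The ring $k[\Delta_Q]$ surjects onto $\cS/\fm_\cS^N$. After the choice of a basis of $M$ we therefore get a homomorphism
\[\phi_N:\cP\to\Mat_{\mu\times\mu}(\cS/\fm_\cS^N),\qquad1\le\mu\le D_F^{5/2}\Nm\fn^4,\]
whose image contains the scalars. Since $k$ is finite, we can pass to a subsequence on which $w$, $\mu$, $\cA$, $A^\pm$ and the initial forms of Lemma \ref{lem:rel} are constant, and on which the corresponding power series converge in $\cP$. For fixed $N_0$ there are only finitely many continuous homomorphisms $\cP\to\Mat_{\mu\times\mu}(\cS/\fm_\cS^{N_0})$. So along a further subsequence the $\phi_N$ converge to a homomorphism $\cP\to\Mat_{\mu\times\mu}(\cS)$. It kills the limits of the power series. Its image is compact, and hence contains the scalars. Proposition \ref{prop:mult} now gives
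\[h^1(\chi)\le C(m+\log\mu)\le C\log(D_F\Nm\fn),\]
where we used that $d$ and $|S|$ are at most $\log_2\Nm\fn$. Here $\fn$ is the enlarged level, and Lemma \ref{lem:cusp} converts this into the stated bound.

It remains to remove \eqref{eq:H}. If $\ell$ is odd and $\chi$ is totally even, then the Euler characteristic formula and Poitou--Tate duality give
\[h^1(G_S,\chi)=h^2(G_S,\chi)\le|S|+h^1(G_S,\omega\chi^{-1}).\]
The character $\omega\chi^{-1}$ is totally odd and is not a power of $\omega$.

Finally suppose that $d$ is odd or $d=2$. Then $2,3,5,7$ span a subgroup of rank at least $3$ in $F^\times/F^{\times2}$. The extension cut out by $\chi$ and $\omega$ has an abelian group with two generators. So it does not contain $\sqrt n$ for some positive $n\mid210$. Over $F(\sqrt n)$ the character $\chi$ is still not a power of $\omega$. In particular it is nontrivial there, so restriction is injective on $H^1$. Passing to this field replaces $d^dD_F\Nm\fn$ by at most a bounded power. After at most two such steps \eqref{eq:H} holds.
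\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
Take $F=\Q$ and $\fn=(\ell f)$. Since $\Gal(K/\Q)$ is abelian and $\chi\ne1$, all groups $H^i(\Gal(K/\Q),\chi)$ vanish. By inflation-restriction and class field theory, $\Hom_{\Gal(K/\Q)}(\Cl_K,\chi)$ embeds into $H^1(G_S,\chi)$.
\end{proof}

\section{Malle's Conjecture for Solvable Extensions}\label{sec:malle}

We deduce Theorem \ref{thm:count} by climbing a chief series, as in \cite{Alb}. Each chief factor is reduced to a character of a totally real field of small degree. This field varies, so we need the uniformity of Theorem \ref{thm:selmer} even when we count over $\Q$.

Fix a totally real field $F$. For a finite set $S$ of primes put $R=\prod_{v\in S}\Nm v$.

\begin{lemma}\label{lem:module}
Let $S$ contain the primes above $\ell$. Let $V$ be an irreducible $\F_\ell[G_S]$-module with solvable image, on which all complex conjugations act by the same scalar. Let $b$ be the dimension of an irreducible constituent $M$ of $V\otimes\overline\F_\ell$. Then
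\[\log|H^1(G_S,V)|\le C\,b^{13/2}\log|V|\,\log R+O_{F,|V|}(1).\]
\end{lemma}

\begin{proof}
Let $H$ be the image of $G_F$, and let $H^0$ be the image of $G_{F(\mu_\ell)}$. If $H^0=1$, restriction to the fixed field $F(\mu_\ell)$ gives $\dim H^1(G_S,V)=O_{F,\ell}(1+|S|)$. This suffices, since $|S|=o(\log R)$.

Otherwise $H^0$ contains a nontrivial abelian normal subgroup $A$ of $H$. The module $M$ is faithful and irreducible, so $M^A=0$. By Clifford theory $M$ is induced from a primitive module $M_1$, of dimension $b_1$, of a subgroup $H_1\supset A$, and $A$ acts on $M_1$ by a nontrivial character. Let $Z\le H_1$ be the subgroup which acts on $M_1$ by scalars, through a character $\chi$. Let $F'$ be the fixed field of $Z$.

All complex conjugations have the same image in $H$, and it lies in $Z$. So $F'$ is totally real, and $\chi$ is constant on its complex conjugations. As $\chi$ is nontrivial on $A\subset H^0\cap Z$, it is not a power of $\omega$. Thus Theorem \ref{thm:selmer} applies to $F'$ and $\chi$.

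The image $\bar H$ of $H_1$ in $\GL(M_1)$ is solvable and primitive. Hence $\Fit(\bar H)/Z(\bar H)$ has order at most $b_1^2$ and is a faithful completely reducible $\bar H/\Fit(\bar H)$-module \cite[Corollary 1.10]{MW}. By the P\'alfy--Wolf theorem, a solvable group with such a module $P$ has order at most $|P|^{9/4}$ \cite[Theorem 3.5]{MW}. So $[H_1:Z]\le b_1^{13/2}$, and
\[[F':F]=(b/b_1)[H_1:Z]\le b^{13/2}.\]

Let $\fn$ be the least common multiple of $\ell$, the conductor of $\chi$, and the primes of $F'$ above $S$. Wild ramification contributes only bounded factors, so $D_{F'}$ and $\Nm\fn$ are $O_{F,|V|}(R^{[F':F]})$. Shapiro's lemma, restriction to $F'$ and Theorem \ref{thm:selmer} give
\[\dim H^1(G_S,M)\le C\,b_1b^{13/2}\log R+O_{F,|V|}(1).\]
Finally, $V\otimes\overline\F_\ell$ is the sum of $\dim V/b$ conjugates of $M$, and $b_1\le b$.
\end{proof}

We now prove a more precise form of Theorem \ref{thm:count}, in which the set of ramified primes is prescribed.

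\begin{theorem}\label{thm:ram}
Let $G\ne1$ be solvable. The number of surjections $G_S\to G$ under which all complex conjugations have the same image in $G/\Fit(G)$ is $O_{F,G}(R^{\vartheta})$, where $\vartheta=C(\log|G|)^8$. If $G'$ is nilpotent, one can take $\vartheta=C\log|G|$.
\end{theorem}

\begin{proof}
We may add the primes dividing $|G|$ to $S$. Take a chief series $1=N_0<\dots<N_t=G$ with factors $V_i=N_i/N_{i-1}$. A surjection $G_S\to G/N_i$ makes $V_i$ an irreducible $G_S$-module, and it has at most $|V_i|\,|H^1(G_S,V_i)|$ lifts to $G/N_{i-1}$.

The group $\Fit(G)$ acts trivially on each $V_i$. For the surjections being counted, the common image of the complex conjugations is central in $G/\Fit(G)$, so it acts on $V_i$ by $\pm1$. Hence Lemma \ref{lem:module} applies, with $b\le\log_2|G|$. Summing over $i$ and using $\sum\log|V_i|=\log|G|$ gives the first claim. If $G'$ is nilpotent, then $G/\Fit(G)$ is abelian, and $b=1$ at every step.
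\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Every field counted by $N^*(F,G;X)$ comes from a surjection as in Theorem \ref{thm:ram}, where $S$ is its set of ramified primes. Each ramified prime divides the discriminant to order at least $a(G)$, so $R\le X^{1/a(G)}$. There are $O_F(X^{1/a(G)})$ such sets $S$. Therefore $N^*(F,G;X)=O_{F,G}(X^{(\vartheta+1)/a(G)})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
For Galois fields we have $|G|=n$ and $a(G)\ge n/2$. A primitive solvable group is affine, so $|G|\le n^{13/4}$ by the P\'alfy--Wolf theorem. Its nontrivial elements fix at most $n/2$ points, so $a(G)\ge n/4$. A transitive solvable group of prime degree is primitive and metabelian. Since abelian extensions of $\Q$ are totally real or CM, all three parts follow from Theorem \ref{thm:count}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alb} B. Alberts, The weak form of Malle's conjecture and solvable groups, \emph{Res. Number Theory} 6 (2020).
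\bibitem{Alb2} B. Alberts, Inertial multiplicity bounds for two dimensional projective representations and bounds for the number of $\mathrm{PSL}_2(\F_q)$ and $\mathrm{PGL}_2(\F_q)$ number fields, arXiv:2609.10245.
\bibitem{BS} A. Brumer and J. Silverman, The number of elliptic curves over $\Q$ with conductor $N$, \emph{Manuscripta Math.} 91 (1996).
\bibitem{CE} F. Calegari and M. Emerton, On the ramification of Hecke algebras at Eisenstein primes, \emph{Invent. Math.} 160 (2005).
\bibitem{Car} H. Carayol, Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert, \emph{Ann. Sci. \'Ecole Norm. Sup.} 19 (1986).
\bibitem{DK} S. Dasgupta and M. Kakde, On constant terms of Eisenstein series, \emph{Acta Arith.} 200 (2021).
\bibitem{DT} A. Dotto and J. A. Thorne, On the modularity of residually reducible Galois representations of rank 2, arXiv:2610.41764.
\bibitem{Duk} W. Duke, Bounds for arithmetic multiplicities, \emph{Proc. ICM Berlin}, Vol. II (1998).
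\bibitem{Dum} N. Dummigan, On a conjecture of Watkins, \emph{J. Th\'eor. Nombres Bordeaux} 18 (2006).
\bibitem{EV} J. Ellenberg and A. Venkatesh, The number of extensions of a number field with fixed degree and bounded discriminant, \emph{Ann. of Math.} 163 (2006).
\bibitem{KW} J. Kl\"uners and J. Wang, $\ell$-torsion bounds for the class group of number fields with an $\ell$-group as Galois group, \emph{Proc. Amer. Math. Soc.} 150 (2022).
\bibitem{LO} R. J. Lemke Oliver, Enumerating Galois extensions of number fields, arXiv:2406.04033.
\bibitem{Mal} G. Malle, On the distribution of Galois groups, \emph{J. Number Theory} 92 (2002).
\bibitem{MW} O. Manz and T. Wolf, \emph{Representations of solvable groups}, LMS Lecture Note Series 185, 1993.
\bibitem{Nek} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310, 2006.
\bibitem{Rib} K. Ribet, A modular construction of unramified $p$-extensions of $\Q(\mu_p)$, \emph{Invent. Math.} 34 (1976).
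\bibitem{Sil} J. Silliman, Group ring valued Hilbert modular forms, arXiv:2009.14353.
\bibitem{SW} C. Skinner and A. Wiles, Residually reducible representations and modular forms, \emph{Publ. Math. IH\'ES} 89 (1999).
\bibitem{Tay} R. Taylor, On Galois representations associated to Hilbert modular forms, \emph{Invent. Math.} 98 (1989).
\bibitem{Tay2} R. Taylor, On the meromorphic continuation of degree two $L$-functions, \emph{Doc. Math.}, Extra Vol. (2006).
\bibitem{TW} R. Taylor and A. Wiles, Ring-theoretic properties of certain Hecke algebras, \emph{Ann. of Math.} 141 (1995).
\bibitem{WWE} P. Wake and C. Wang-Erickson, The rank of Mazur's Eisenstein ideal, \emph{Duke Math. J.} 169 (2020).
\bibitem{Wei} A. Weiss, The least prime ideal, \emph{J. Reine Angew. Math.} 338 (1983).
\bibitem{Wil} A. Wiles, On ordinary $\lambda$-adic representations associated to modular forms, \emph{Invent. Math.} 94 (1988).
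\end{thebibliography}

\end{document}
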